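\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\theenumi)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\pD}{{}^p\!D}
\newcommand{\kb}{\overline{k}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\title{Formal nearby cycles and the decomposition theorem\\ in mixed characteristic}
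\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the decomposition theorem and the relative hard Lefschetz theorem for a projective morphism from a regular scheme to an excellent scheme, provided that its fibers of characteristic $0$ are finite. This covers resolutions of isolated singularities of mixed characteristic and morphisms between regular models, in every dimension and without algebraizability. Over a $p$-adic integer ring, we also prove Gabber's purity theorem for every model of a smooth variety, and the decomposition theorem for arbitrary models of abelian schemes and of families of hypersurfaces with smooth total space.
\end{abstract}

\section{Introduction}
The decomposition theorem of Beilinson, Bernstein, Deligne and Gabber \cite{BBD} describes the direct image of an intersection complex under a projective morphism of varieties over a field. It rests on Gabber's purity theorem, whose proof uses products over a finite field and has no direct analogue over $\Z_p$. Over a $p$-adic integer ring, even the case of the structure morphism is open. That case is governed by the weight-monodromy conjecture, which is known for surfaces \cite{RZ}, \cite{dJ} and for complete intersections in toric varieties \cite{Sch}; see also \cite{EK}. Hansen and Zavyalov \cite{HZ} proved a local form of the conjecture for formal schemes whose generic fiber has \'etale coordinates. Yang \cite{Yang} recently proved the decomposition theorem for $p$-adic rigid spaces, which is a statement about generic fibers.

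In this paper, we prove the decomposition theorem in mixed characteristic under a hypothesis on the fibers of characteristic $0$. The fibers of positive characteristic are arbitrary. Our main result is the following (for the conventions, see Section \ref{subsec:perv}):

\begin{thm}\label{thm:main}
Let $Y$ be an excellent scheme with a dimension function $\delta$, on which $\ell$ is invertible. Let $f\colon X\to Y$ be a projective morphism from a regular scheme, with $\delta=n$ at the generic points of $X$. Assume that the fiber of $f$ over every point of characteristic $0$ is finite. Then $K=Rf_*\Ql[n]$ has the following properties:
\begin{enumerate}
\item If $\lambda$ is the first Chern class of an $f$-ample line bundle, then $\lambda^a\colon\pH^{-a}(K)\to\pH^a(K)(a)$ is an isomorphism for every $a\ge0$.
\item There is an isomorphism $K\cong\bigoplus_a\pH^a(K)[-a]$.
\item Each $\pH^a(K)$ is a finite direct sum of intersection complexes of lisse sheaves.
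\end{enumerate}
\end{thm}

The theorem applies to projective resolutions of isolated singularities of residue characteristic $p$, and to projective morphisms between regular models of a smooth variety. The scheme $Y$ need not be algebraizable, and its residue fields are arbitrary. For example, we may take $Y=\Spec A$, where $\Spf A$ is an affine open of a Rapoport-Zink space.

Now let $\OO$ be the ring of integers of a $p$-adic field $F$, with residue field $k$. We call a complex $K$ on a scheme of finite type over $\OO$ \emph{pure of weight $w$} if $i^*K$ is mixed of weights $\le w$ and $i^!K$ is mixed of weights $\ge w$, where $i$ is the inclusion of the special fiber. In this setting we can allow singular models and some generic fibers of positive relative dimension.

\begin{thm}\label{thm:main2}
Let $f\colon X\to Y$ be a projective morphism of schemes of finite type over $\OO$. Assume that $X$ is flat and that $X_F$ is smooth of pure dimension $n-1$. Let $\IC_X$ be the intermediate extension of $\Ql[n]$ from $X_F$ to $X$.
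\begin{enumerate}
\item The complex $\IC_X$ is pure of weight $n$.
\item Assume that $f_F$ is the composite of $q\colon X_F\to T$ and a finite morphism $T\to Y_F$, where $T$ is smooth and equidimensional, and $q$ is one of the following:
\begin{itemize}
\item[\rm(a)] the identity;
\item[\rm(b)] an abelian scheme, or a fiber product of smooth projective families of geometrically connected curves;
\item[\rm(c)] a divisor in $\PP^N_T$ defined by a homogeneous polynomial, with arbitrary singular fibers.
\end{itemize}
Then each $\pH^a(Rf_*\IC_X)$ is pure of weight $n+a$ and is a finite direct sum of intersection complexes. Over the strict henselization $\OO^\ur$, the complex $Rf_*\IC_X$ is the direct sum of its shifted perverse cohomology sheaves.
\item In the case {\rm(a)}, the relative hard Lefschetz theorem holds for $Rf_*\IC_X$, and the splitting exists over $\OO$.
\end{enumerate}
\end{thm}

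A version with coefficients is given in Theorem \ref{thm:dec}. As a consequence of the two theorems, the links of isolated singularities of mixed characteristic satisfy the same purity as in equal characteristic (Corollary \ref{cor:link}).

We do not prove the decomposition theorem for all projective morphisms. Indeed, Theorem \ref{thm:main2} ii) for $Y=\Spec\OO$ says that the inertia invariants of $H^m(X_{\overline F},\Ql)$ have weights $\le m$. If this held for all $X$, the argument of \cite[1.8.4]{De80} would give the weight-monodromy conjecture. For $Y=\Spec\OO$ the case (c) is contained in Scholze's theorem \cite{Sch}.

Our method is as follows. By a criterion in \cite{BBD}, purity amounts to a bound on the weights in the top cohomology of affinoids. For affinoids with \'etale coordinates this bound follows from \cite{HZ}, which is our only perfectoid input. We extend it to every affine local complete intersection. The point is that such a scheme becomes a set-theoretic complete intersection on an affine flag bundle, and that a Kummer sheaf then trades its equations for additional coordinates without changing the bound. Once purity is known, the splitting and the hard Lefschetz theorem follow the pattern of \cite[5.4]{BBD}.

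For Theorem \ref{thm:main}, we work with the spectrum of a complete local ring and use regular base change, as Mieda \cite{Mie} did in his construction of formal nearby cycles. We realize the given morphism as a transversal slice of a morphism of finite type by Popescu's theorem. This idea also appears in \cite{Yang}. To control the supports, we choose the morphism of finite type so that the slice passes through a stratum of the correct codimension.

The paper is arranged as follows. Section 2 contains preliminaries on perverse sheaves and on local complete intersections. In Section 3 we prove the weight estimate and deduce purity. In Section 4 we prove Theorem \ref{thm:main2}, and in Section 5 we deduce Theorem \ref{thm:main}.

\bigbreak
\noindent{\bfseries Notation}\quad
All schemes are separated, noetherian, excellent and finite-dimensional, and the prime $\ell$ is invertible on them. We write $D(Y)=D^b_c(Y,\Ql)$, and $\DD$ for Verdier duality. Let $F$ be a finite extension of $\Q_p$ with $p\ne\ell$, $\varpi$ a uniformizer of $\OO$, $I$ the inertia group of $F$, and $C$ the completion of $\overline F$. For an $\OO$-scheme $Y$, the inclusions of $Y_k$ and $Y_F$ are denoted by $i$ and $j$, and the nearby cycle functor by $R\psi_Y$. A variety means a scheme of finite type over a field.

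\section{Preliminaries}
\subsection{Preliminaries on perverse sheaves}\label{subsec:perv}
We use the six operations of \cite{ILO} with $\ell$-adic coefficients \cite[Section 6]{BS}, and the perverse $t$-structure attached to a dimension function $\delta$ (\cite{Gab}, \cite[2.2]{Mor}). For $y\in Y$, let $i_y^*K$ and $i_y^!K$ be the geometric stalk and costalk of $K$. Then $K\in\pD^{\le0}$ means that $H^m(i_y^*K)=0$ for $m>-\delta(y)$, and $K\in\pD^{\ge0}$ means that $H^m(i_y^!K)=0$ for $m<-\delta(y)$. A scheme of finite type over $Y$ carries the function $x\mapsto\delta(y)+\operatorname{tr.deg}\kappa(x)/\kappa(y)$, where $y$ is the image of $x$. We need the following facts.
\begin{itemize}
\item If $v$ is affine and of finite type, then $Rv_*$ is right $t$-exact and $Rv_!$ is left $t$-exact \cite[XV]{ILO}.
\item Absolute purity holds, and cycle classes are compatible with transversal base change \cite[XVI]{ILO}. In particular, the shifted constant sheaf on a regular scheme is its intersection complex.
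\item Pull-back by a regular morphism $g$ commutes with $Rj_*$ and $i^!$ for all open immersions $j$ and closed immersions $i$ \cite[XVII]{ILO}. It is $t$-exact for the function $y'\mapsto\delta(g(y'))-c(y')$, where $c(y')$ is the codimension of $y'$ in its fiber.
\item The property i) in Theorem \ref{thm:main} implies ii), for any complex $K$ \cite{De94}.
\end{itemize}
On varieties we use the usual perversity. On $\Spec\OO$ we let $\delta$ be $0$ at the closed point and $1$ at the generic point. Thus, if $Y$ is of finite type over $\OO$ and $P$ is perverse on the variety $Y_F$, we get a perverse sheaf $\IC(P)=j_{!*}(P[1])$ on $Y$.

\begin{defn}
A perverse sheaf $P$ is \emph{split by supports} if it is a finite direct sum of intermediate extensions of shifted lisse sheaves on regular locally closed subschemes. For a point $y$, we denote by $\theta_y(P)$ the natural map $H^{-\delta(y)}(i_y^!P)\to H^{-\delta(y)}(i_y^*P)$.
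\end{defn}

The following is the criterion of intersection forms of de Cataldo and Migliorini \cite{dCM}.

\begin{lem}\label{lem:split}
Let $P$ be a perverse sheaf on $Y$.
\begin{enumerate}
\item Let $i$ be a closed immersion with open complement $j$. Then $P\cong j_{!*}j^*P\oplus i_*V$ for some $V$ if and only if $\pH^0(i^!P)\to\pH^0(i^*P)$ is an isomorphism.
\item $P$ is split by supports if and only if $\theta_y(P)$ is an isomorphism for every $y$.
\end{enumerate}
\end{lem}

\begin{proof}
The two objects in i) are the largest subobject and the largest quotient of $P$ supported on the closed subset. If the map is an isomorphism, they split off, and the complement has no such subobject or quotient. The converse is clear.

For an intersection complex with irreducible support, $\theta_y$ is the identity at the generic point of the support, and its source and target vanish elsewhere. Conversely, assume that every $\theta_y(P)$ is an isomorphism, and let $U$ be a maximal open subset on which $P$ is split by supports. Suppose that $Z=Y\setminus U$ has a generic point $y$. Remove a closed subset of $Z$ not containing $y$, so that $Z$ is regular and irreducible and $i_Z^*P$, $i_Z^!P$ have lisse cohomology. The map in i) is then a map of shifted lisse sheaves with stalk $\theta_y(P)$. Hence $P$ is split by supports on $U\cup Z$, which contradicts the maximality.
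\end{proof}

\subsection{Preliminaries on weights}\label{subsec:weights}
We recall the following results on mixed complexes on varieties over $k$.
\begin{itemize}
\item[(W1)] Proper direct images preserve both bounds on weights, and $Rf_*$ preserves lower bounds. A complex has weights $\le w$ (resp.\ $\ge w$) if and only if each $\pH^a$ has weights $\le w+a$ (resp.\ $\ge w+a$). These bounds pass to perverse subquotients \cite[5.1.14, 5.3.1, 5.4.1]{BBD}.
\item[(W2)] If $K$ has weights $\le w$ and $L$ has weights $\ge w$, every morphism $K\to L[1]$ vanishes over $\kb$ \cite[5.1.15]{BBD}.
\item[(W3)] A mixed perverse sheaf $Q$ has weights $\ge w$ if $H^0(V_{\kb},Q)$ has weights $\ge w$ for every affine \'etale $V$ \cite[5.2.1]{BBD}.
\item[(W4)] A pure perverse sheaf is semisimple over $\kb$ \cite[5.3.8]{BBD}. By Lemma \ref{lem:split}, it is therefore split by supports.
\end{itemize}

\begin{defn}
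A perverse sheaf on an $F$-variety $S$ is \emph{geometric of weight $w$} if it is a direct summand of $\pH^a(Rg_*\Ql[d])(b)$, where $g\colon Z\to S$ is projective, $Z$ is smooth of pure dimension $d$, and $w=d+a-2b$.
\end{defn}

The dual of such a sheaf is geometric of weight $-w$. By \cite[6.2.5, 6.2.10]{BBD}, a geometric sheaf is split by supports, and its direct image under a projective morphism satisfies the relative hard Lefschetz theorem. Hence that direct image is the sum of its shifted perverse cohomology sheaves over $F$.

\begin{lem}\label{lem:mixed}
Let $Y$ be affine of finite type over $\OO$, and $P$ a geometric perverse sheaf on $Y_F$. Then $i^*Rj_*P$ is mixed.
\end{lem}

\begin{proof}
Up to a shift and a twist, $P$ is a direct summand of $Rg_*\Ql$ with $g\colon Z\to Y_F$ as above. By \cite[Theorem 6.5]{dJ}, there is a regular scheme $Z'$, proper over $Y$, such that $Z'_F$ is an alteration of $Z$ and the special fiber is supported on a strict normal crossing divisor. The constant sheaf on $Z$ is a direct summand of the direct image from $Z'_F$. On $Z'$, the sheaves $i^*R^mj_*\Ql$ are mixed by absolute purity. We conclude by proper base change.
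\end{proof}

\subsection{Preliminaries on local complete intersections}
For a function $g$ on an $F$-variety, consider the double cover $z^2=1-g$ of the open subset $g\ne1$. Let $\mathcal K_g$ be the anti-invariant part of the direct image of $\Ql$, extended by zero. The next lemma is a tame form of dimensional reduction (cf.\ \cite[Appendix]{Dav}).

\begin{lem}\label{lem:kummer}
Let $\rho\colon E\to S$ be a vector bundle of rank $c$, and $g$ a function on $E$ which is linear on the fibers. Let $Z\subset S$ be the closed subset over which $g$ vanishes identically. Then $R\rho_!\mathcal K_g\cong\Q_{\ell,Z}(-c)[-2c]$.
\end{lem}

\begin{proof}
Over a geometric point outside $Z$, the sheaf is the pull-back of a non-trivial Kummer sheaf on $\A^1\setminus\{1\}$ by a linear projection. Its compactly supported cohomology is zero. Over $Z$, the sheaf $\mathcal K_g$ is constant.
\end{proof}

The following proposition uses a thickening of the conormal directions, in the spirit of Ferrand and Boraty\'nski \cite{Bor}.

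\begin{prop}\label{prop:stci}
Let $U$ be an affine local complete intersection over $F$ of pure dimension $d$. Then there exist
\begin{itemize}
\item a smooth affine morphism $\rho\colon U_1\to U$ of relative dimension $2r$, such that $\Ql(-r)[-2r]$ is a direct summand of $R\rho_!\Ql$,
\item an affine scheme $U'$, \'etale over some $\A^N_F$, and a closed immersion $U_1\hookrightarrow U'$,
\item and $c=N-d-2r$ functions on $U'$ whose common zero set is $U_1$.
\end{itemize}
\end{prop}

\begin{proof}
Let $E$ be the conormal bundle of $U$ in an affine space, and choose $E'$ such that $E\oplus E'$ is free. Let $U_1\to U$ classify decompositions of both $E$ and $E'$ into ordered direct sums of line bundles. It is affine, since its fibers are quotients of a reductive group by a maximal torus. It is a tower of affine bundles of total rank $r$ over a product of two flag bundles, of relative dimension $r$. This gives the first condition.

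On $U_1$ we have $E\oplus E'=\bigoplus_sL_s$. Let $(M_\alpha)_{\alpha\in A}$ be the family consisting of all $L_s$ and all $L_s\otimes L_t^{-1}$. Its direct sum is free, and $\Omega_{U_1/U}$ is the sum of some of the $L_s\otimes L_t^{-1}$. Embed $U_1$ in $\A^N$ with ideal $J$. Modulo trivial bundles, the class of $J/J^2$ in $K_0(U_1)$ is $[E]-[\Omega_{U_1/U}]$. Hence it is the class of $\bigoplus_{\alpha\in A_0}M_\alpha$ for a subset $A_0\subset A$. Put $D=\dim U_1+1$ and $m=2^{D-1}-1$. Increasing $N$ adds trivial summands to $J/J^2$, so we may assume that
\begin{equation}\label{eq:conormal}
J/J^2\cong\bigoplus_{\alpha\in A_0}M_\alpha\oplus\Bigl(\bigoplus_{\alpha\in A}M_\alpha\Bigr)^{\oplus m}\oplus\OO_{U_1}^{\oplus e},
\end{equation}
with $e$ as large as we wish.

For a line bundle $M$ on $U_1$, the dual $M^{-1}$ is generated by $D$ sections, and the Koszul complex gives $(1-[M])^D=0$. Separating odd and even exponents, we find positive integers $a_0,\dots,a_m$ and $b_1,\dots,b_m$, independent of $M$, such that
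\[
\sum_{\nu=0}^m[M^{a_\nu}]=1+\sum_{\nu=1}^m[M^{b_\nu}].
\]
In \eqref{eq:conormal}, replace the $m+1$ copies of $M_\alpha$ by the $M_\alpha^{a_\nu}$ if $\alpha\in A_0$, and the $m$ copies of $M_\alpha$ by the $M_\alpha^{b_\nu}$ if $\alpha\notin A_0$. The class of the resulting bundle is
\[
\#A_0+e+\sum_{\nu=1}^m\psi^{b_\nu}\Bigl(\sum_{\alpha\in A}[M_\alpha]\Bigr),
\]
where $\psi^b$ is the Adams operation. This is an integer, so the bundle is free for large $e$. Thus we have written $J/J^2=\bigoplus_{\beta=1}^cN_\beta$ with line bundles $N_\beta$, and found $n_\beta\ge1$ such that $\bigoplus_\beta N_\beta^{n_\beta}$ is free.

The $N_\beta$ extend to an affine \'etale neighborhood $U'$ of $U_1$ in $\A^N$ \cite[Tag 07M5]{St}. Lift $N_\beta\to J/J^2$ to $s_\beta\colon N_\beta\to J\OO_{U'}$. After replacing $U'$ by a principal open subset containing $U_1$, the $s_\beta$ generate $J\OO_{U'}$, and $\bigoplus_\beta N_\beta^{n_\beta}$ is free on $U'$. The map $(s_\beta^{n_\beta})\colon\bigoplus_\beta N_\beta^{n_\beta}\to\OO_{U'}$ gives the required functions.
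\end{proof}

\section{Weights of nearby cycles}
\subsection{The basic estimate}
For an affine scheme $Y$ of finite type over $\OO$ and $L\in D(Y_F)$, we put
\[
\HH^m(Y,L)=H^m(Y_{\kb},R\psi_YL).
\]
The functor $R\psi_Y$ is $t$-exact \cite[4.5]{Ill}. By Artin's vanishing theorem, $\HH^0(Y,-)$ is therefore right exact on perverse sheaves. Moreover, for $L\in\pD^{\le0}$ we have $\HH^m(Y,L)=0$ for $m>0$ and $\HH^0(Y,L)=\HH^0(Y,\pH^0L)$.

\begin{prop}\label{prop:estimate}
Let $U$ be an affine local complete intersection over $F$ of pure dimension $d$, with dualizing complex $\omega_U$. For every morphism $\pi\colon U\to Y_F$, the space of coinvariants $\HH^0(Y,R\pi_*\omega_U[-d])_I$ has weights $\ge-d$.
\end{prop}

We use two results from rigid geometry. The first is \cite[Theorem 1.4.3]{HZ}.

\begin{thm}[Hansen-Zavyalov]\label{thm:HZ}
Let $\mathcal W$ be an admissible formal $\OO$-scheme whose generic fiber has an \'etale morphism to the closed unit polydisc of dimension $d$. Then the $a$-th graded piece of the monodromy filtration on the perverse sheaf $R\Psi_{\mathcal W}\Ql[d]$ is pure of weight $d+a$.
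\end{thm}

The second is Huber's theorem on tubular neighborhoods (\cite[Section 2]{Hu98}; see also \cite[Section 4]{Ito}). Let $\mathbb X$ be a separated adic space of finite type over $C$, $\mathbb D$ a closed adic subspace, and $\mathbb X(\varepsilon)$ the complement of the tube of radius $<\varepsilon$ around $\mathbb D$. Then
\begin{equation}\label{eq:huber}
H^m_c(\mathbb X(\varepsilon),\Z/\ell)\longrightarrow H^m_c(\mathbb X\setminus\mathbb D,\Z/\ell)
\end{equation}
is bijective for all $m$, provided that $\varepsilon$ is small enough.

\begin{proof}[Proof of Proposition \ref{prop:estimate}]
First assume that $U$ is \'etale over $\A^d_F$. Then $\omega_U[-d]=\Ql(d)[d]$, and we have to show that $\HH^d(Y,R\pi_*\Ql)_I$ has weights $\ge d$. Let $\mathbb Y$ be the generic fiber of the $\varpi$-adic completion of $Y$, and $W$ its inverse image in the adic space attached to $U$. For $\Lambda=\Z/\ell^\nu$, the comparison theorems \cite[3.5.13, 3.8.1]{Hu96} give
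\[
H^m(Y_{\kb},R\psi_YR\pi_*\Lambda)=H^m(W_C,\Lambda).
\]
Embed $U$ as a closed subscheme of $\A^M\times Y_F$, and let $W_s\subset W$ be the affinoid on which the $M$ coordinates are bounded by $|\varpi|^{-s}$. Apply \eqref{eq:huber} to the closure of $W$ in $\PP^M\times\mathbb Y$ and its hyperplane section at infinity. By Poincar\'e duality \cite[7.5]{Hu96}, the restriction $H^*(W_C,\Lambda)\to H^*(W_{s,C},\Lambda)$ is bijective for large $s$ when $\nu=1$. The five lemma gives the same for all $\nu$, with the same $s$. Hence
\[
\HH^d(Y,R\pi_*\Ql)=H^0(\mathcal W_{\kb},R\Psi_{\mathcal W}\Ql[d]),
\]
where $\mathcal W$ is an affine admissible formal model of $W_s$.

After rescaling the \'etale coordinates, Theorem \ref{thm:HZ} applies to $\mathcal W$. The cokernel $Q$ of the monodromy operator has graded pieces only in degrees $a\ge0$, so it has weights $\ge d$. By right exactness, our space of coinvariants is a quotient of $H^0(\mathcal W_{\kb},Q)$, which has weights $\ge d$ by (W1).

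Next we treat the general case. A closed embedding of $Y$ does not change $\HH^0$, so we may assume that $Y$ is an affine space. Take $U_1$, $U'$ and functions $g_1,\dots,g_c$ as in Proposition \ref{prop:stci}, and extend $\pi\circ\rho$ to a morphism $U'\to Y_F$. Put $g=\sum_\beta t_\beta g_\beta$ on $U'\times\A^c$, and let $U''$ be the affine scheme defined by $z^2=1-g$ and $z\ne0$. It is \'etale over an affine space of dimension $d''=d+2(r+c)$.

By Lemma \ref{lem:kummer}, $\Q_{\ell,U_1}(-c)[-2c]$ is a direct summand of the direct image with compact support of $\Q_{\ell,U''}$ to $U'$. Combine this with the property of $\rho$ and dualize. We find that $R\pi_*\omega_U[-d](r+c)$ is a direct summand of the direct image of $\omega_{U''}[-d'']$ to $Y_F$. By the first case, the weights in question are $\ge-d''+2(r+c)=-d$.
\end{proof}

\subsection{Elementary perverse sheaves}
If $U$ is a local complete intersection of pure dimension $d$, then $\Q_{\ell,U}[d]$ is perverse. Hence $R\pi_!\Ql[d]\in\pD^{\ge0}$ for every affine morphism $\pi$ with source $U$.

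\begin{defn}
Let $P$ be a perverse sheaf on an $F$-variety $S$.
\begin{enumerate}
\item We say that $P$ satisfies $(E_w)$ if, on every affine open subscheme $S'\subset S$, it embeds into a finite direct sum of sheaves of the form $\pH^0(R\pi_!\Ql[d])(b)$. Here $\pi\colon U\to S'$ is affine, $U$ is a local complete intersection of pure dimension $d$, and $d-2b=w$.
\item We say that $P$ is \emph{elementary of weight $w$} if it is geometric of weight $w$, satisfies $(E_w)$, and $\DD P$ satisfies $(E_{-w})$.
\end{enumerate}
\end{defn}

Elementary sheaves are stable under duality, Tate twists, direct summands and finite direct images. If $S$ is affine, they are also stable under shifted pull-back by smooth morphisms. On a smooth variety of pure dimension $d$, the sheaf $\Ql[d]$ is elementary of weight $d$: take $\pi=\mathrm{id}$.

\begin{prop}\label{prop:abelian}
Let $T$ be smooth of pure dimension $t$, $A\to T$ an abelian scheme, and $V$ the first direct image of $\Ql$. Then $V^{\otimes a}[t]$ is elementary of weight $t+a$ for every $a\ge0$.
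\end{prop}

\begin{proof}
The sheaf is geometric, as we see from the $a$-fold fiber product of $A$. Since $V^\vee\cong V(1)$, it suffices to check $(E_{t+a})$. We may assume that $T$ is affine and that $A$ has constant relative dimension $g\ge1$.

Let $\widetilde A\subset\PP^N\times T$ be the blow-up of the zero section, and $E$ its exceptional divisor. We use Benoist's Bertini theorem \cite[Th\'eor\`eme 1.6]{Ben}. It says that, for a flat family of geometrically integral Cohen-Macaulay subvarieties of $\PP^N$ of dimension $\ge2$, a general hypersurface of large degree cuts a geometrically integral divisor on every member. Applying it $g-1$ times, we get a complete intersection $\Gamma\subset\widetilde A$ which is a flat family of geometrically integral curves over $T$.

Every fiber of $\Gamma$ meets $E$, because the fibers of $E$ have dimension $g-1$. No fiber lies in $E$, because its intersection number with the pull-back of an ample class of $A$ is positive. Hence $E\cap\Gamma$ is a relatively ample Cartier divisor. So $U=\Gamma\setminus E$ is affine, and $\pi\colon U\to T$ is flat with local complete intersection fibers.

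Pull-back by the proper morphism $U\to A\setminus\{0\}$ gives a map $V\to R^1\pi_!\Ql$. It is injective by the weak Lefschetz theorem on the fibers of $\widetilde A$. As $\pi_!\Ql=0$, it defines a morphism $V[-1]\to R\pi_!\Ql$. Let $\pi_a\colon U_a\to T$ be the $a$-fold fiber product of $U$, a local complete intersection of dimension $t+a$. By the K\"unneth formula we obtain
\[
V^{\otimes a}[t]\longrightarrow\pH^0(R\pi_{a!}\Ql[t+a]),
\]
which is injective on a dense open subset. The source has no non-zero subobject with smaller support, so the map is injective.
\end{proof}

\begin{prop}\label{prop:examples}
Let $q\colon Z\to T$ be as in {\rm(a)}, {\rm(b)} or {\rm(c)} of Theorem \ref{thm:main2}, with $Z$ smooth of pure dimension $d$. Then $P_a=\pH^a(Rq_*\Ql[d])$ is elementary of weight $d+a$ for every $a$.
\end{prop}

\begin{proof}
Each $P_a$ is geometric and $\DD P_a\cong P_{-a}(d)$, so it suffices to check $(E_{d+a})$. The case (a) is clear. In the case (b), each $R^mq_*\Ql$ is a sum of Tate twists of direct summands of tensor powers of $V$, where $V$ comes from the abelian scheme or from the product of the Jacobians. Thus Proposition \ref{prop:abelian} applies.

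In the case (c), let $g$ be the defining polynomial and $e$ its degree. Note that $d=\dim T+N-1$. The complement of $Z$ in $\PP^N_T$ is affine over $T$. By the weak Lefschetz theorem and duality, $P_a$ for $a\ne0$ is zero or a Tate twist of $\Ql[\dim T]$ of weight $d+a$.

It remains to consider $P_0$. Let $B$ be the blow-up of the zero section of $\A^{N+1}_T$, that is, the total space of $\OO(-1)$ on $\PP^N_T$. Let $B'$ be the total space of $\OO(-e)$. The function $g$ descends along the finite flat morphism $B\to B'$ to a function which is linear on the fibers of $B'$. By Lemma \ref{lem:kummer}, $Rq_*\Ql(-1)[-2]$ is a direct summand of the direct image with compact support of $\mathcal K_g$ from $B$ to $T$. The sheaf $\mathcal K_g$ is constant along the zero section. By the blow-up formula, this direct image is therefore
\[
R\pi_{0!}\mathcal K_g\oplus\bigoplus_{s=1}^N\Ql(-s)[-2s],
\]
where $\pi_0\colon\A^{N+1}_T\to T$ is the projection. The first term is a direct summand of $R\pi_!\Ql$, where $\pi\colon U\to T$ is the smooth affine $T$-scheme defined by $z^2=1-g$ and $z\ne0$. It has dimension $d+2$. Shift by $d+2$ and take $\pH^0$. The second term contributes only for $2s=N+1$, and then it has weight $\dim T+N+1=d+2$. Hence $P_0(-1)$ satisfies $(E_{d+2})$.
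\end{proof}

\subsection{Purity of intermediate extensions}
\begin{thm}\label{thm:purity}
Let $Y$ be of finite type over $\OO$, and $P$ an elementary perverse sheaf of weight $w$ on $Y_F$. Then $\IC(P)$ is pure of weight $w+1$.
\end{thm}

\begin{proof}
We may assume that $Y$ is affine. The dual of $\IC(P)$ on $Y$ is $\IC((\DD P)(1))$, and $(\DD P)(1)$ is elementary of weight $-w-2$. So it suffices to prove that $i^!\IC(P)$ is mixed of weights $\ge w+1$.

Since $j$ is affine, there is an exact sequence of perverse sheaves
\[
0\longrightarrow\IC(P)\longrightarrow Rj_*P[1]\longrightarrow i_*Q\longrightarrow0,\qquad Q=\pH^1(i^*Rj_*P).
\]
Hence $i^!\IC(P)=Q[-1]$, and $Q$ is mixed by Lemma \ref{lem:mixed}. We will show that $Q$ has weights $\ge w+2$ by means of (W3).

An affine scheme \'etale over $Y_k$ is the special fiber of an affine scheme $V$ \'etale over $Y$ \cite[Tag 04D1]{St}. Over $\kb$ we have $i^*Rj_*P=R\Gamma(I,R\psi_YP)$, which lies in perverse degrees $0$ and $1$. By Artin's vanishing theorem,
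\[
H^0(V_{\kb},Q)=H^1(V_{\kb},i^*Rj_*P)=H^1\bigl(I,\HH^0(V,P)\bigr)=\HH^0(V,P)_I(-1).
\]
Dualize the condition $(E_{-w})$ for $\DD P$ and restrict it to $V_F$. It shows that $P|_{V_F}$ is a quotient of a finite sum of sheaves $\pH^0(R\pi_*\omega_U[-d])(-b)$, with $U$ affine and $d-2b=-w$. By right exactness and Proposition \ref{prop:estimate}, $\HH^0(V,P)_I$ has weights $\ge-d+2b=w$. Therefore $H^0(V_{\kb},Q)$ has weights $\ge w+2$.
\end{proof}

\section{The decomposition theorem over $\OO$}
In this section, $f\colon X\to Y$ is a projective morphism of schemes of finite type over $\OO$, and $P$ is an elementary perverse sheaf of weight $w$ on $X_F$. We put
\[
K=Rf_*\IC(P),\qquad P_a=\pH^a(Rf_{F*}P).
\]

\begin{thm}\label{thm:dec}
Assume that $P_a$ is elementary of weight $w+a$ for every $a$. This is automatic if $f_F$ is finite.
\begin{enumerate}
\item We have $\pH^a(K)\cong\IC(P_a)\oplus i_*V_a$, where $V_a$ is a pure perverse sheaf of weight $w+1+a$ on $Y_k$. In particular, $\pH^a(K)$ is pure and split by supports.
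\item Over $\OO^\ur$, there is an isomorphism $K\cong\bigoplus_a\pH^a(K)[-a]$.
\item If $f_F$ is finite, then $\lambda^a\colon\pH^{-a}(K)\to\pH^a(K)(a)$ is an isomorphism for every $a\ge0$ and every $f$-ample class $\lambda$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main2} follows from this theorem, Theorem \ref{thm:purity} and Proposition \ref{prop:examples}, by taking $P=\Ql[n-1]$.

\begin{rem}
By Proposition \ref{prop:abelian}, we may take for $P$ the automorphic local systems obtained from the universal abelian scheme on a Shimura variety of Hodge type. Thus Theorem \ref{thm:dec} applies to every projective change of level morphism between integral models, whatever the level at $p$.
\end{rem}

\subsection{Splitting}
\begin{proof}[Proof of Theorem \ref{thm:dec} i), ii)]
Put $M=\bigoplus_a\IC(P_a)[-a]$. By Theorem \ref{thm:purity} and (W1), both $K$ and $M$ are pure of weight $w+1$. By Section \ref{subsec:weights}, we can choose an isomorphism $j^*M\cong j^*K$. The obstruction to extending it to a morphism $M\to K$ is a morphism $i^*M\to i^!K[1]$, which vanishes over $\kb$ by (W2). The same holds for its inverse. So we have morphisms $M\to K\to M$ over $\OO^\ur$ whose composite is the identity on the generic fiber. The composite induces the identity on each $\IC(P_a)$, hence is an isomorphism. Therefore
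\begin{equation}\label{eq:geom}
K\cong M\oplus K'\quad\text{over }\OO^\ur,
\end{equation}
where $K'$ is supported on the special fiber.

The criterion of Lemma \ref{lem:split} i) can be checked over $\OO^\ur$. Thus $\pH^a(K)=\IC(P_a)\oplus i_*V_a$ over $\OO$, where $i_*V_a$ becomes $\pH^a(K')$ over $\OO^\ur$. Consider the natural maps
\[
\pH^a(i_*i^!K)\longrightarrow\pH^a(K)\longrightarrow\pH^a(i_*i^*K).
\]
By \eqref{eq:geom}, the first has image $i_*V_a$, and the second is injective on $i_*V_a$. By (W1), $V_a$ is therefore pure of weight $w+1+a$. Together with (W4), this proves i).

For ii), consider the natural morphism $i_*V_a[-a]\to{}^p\tau_{\ge a}K$. The obstruction to lifting it to $K$ is a morphism $V_a[-a]\to i^!({}^p\tau_{<a}K)[1]$. By i), the complex $i^!({}^p\tau_{<a}K)$ has weights $\ge w+1$, so the obstruction vanishes over $\kb$. These lifts and $M\to K$ define a morphism $M\oplus\bigoplus_ai_*V_a[-a]\to K$ over $\OO^\ur$, which is an isomorphism on perverse cohomology.
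\end{proof}

\subsection{The relative hard Lefschetz theorem}
We adapt the proof of \cite[5.4.10]{BBD}. It applies because finiteness of the generic fiber is inherited by the universal hyperplane section.

\begin{proof}[Proof of Theorem \ref{thm:dec} iii)]
We use induction on $a$, for all $f$ and $P$ at once. The case $a=0$ is trivial. We may assume that $Y$ is affine, that $X\subset\PP^N_Y$ with $N\ge1$, and that $\lambda$ is the hyperplane class. Then $X_F$ is affine. We check the isomorphism over $\OO^\ur$ and omit Tate twists.

Let $\check\PP$ be the dual projective space, $u\colon Y\times\check\PP\to Y$ the projection, and $H\subset X\times\check\PP$ the universal hyperplane section. It is a $\PP^{N-1}$-bundle over $X$, and $h\colon H\to Y\times\check\PP$ is finite on generic fibers. The pull-back of $\IC(P)[N-1]$ to $H$ is the intermediate extension of an elementary sheaf. Let $K_H$ be its direct image under $h$, and put $Q_b=\pH^b(K_H)$. We have restriction and Gysin maps
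\[
r_b\colon u^*\pH^{b-1}(K)[N]\longrightarrow Q_b,\qquad g_b\colon Q_b\longrightarrow u^*\pH^{b+1}(K)[N].
\]
The complement of $H$ is affine over $Y\times\check\PP$. Hence $r_b$ is an isomorphism for $b<0$ and a monomorphism for $b=0$. Dually, $g_b$ is an isomorphism for $b>0$ and an epimorphism for $b=0$. The class of $H$ differs from $\lambda$ by a class from $\check\PP$. The latter vanishes locally on $Y\times\check\PP$, so it acts by zero on perverse cohomology. Therefore
\[
u^*(\lambda^a)=g_{a-1}\circ\lambda^{a-1}\circ r_{1-a}.
\]
For $a\ge2$, the claim follows from the induction hypothesis for $h$.

It remains to show that $g_0\circ r_0$ is an isomorphism. The sheaves $\pH^b(K)$ for $b\ne0$ are supported on the special fiber; let $l_b$ be their lengths. By i) and (W4), we have $Q_0=Q^{\mathrm{hor}}\oplus Q^{\mathrm c}\oplus Q'$, where $Q^{\mathrm{hor}}$ is an intermediate extension from the generic fiber and $Q^{\mathrm c}\oplus Q'$ is semisimple on the special fiber. Here $Q^{\mathrm c}$ collects the simple summands of the form $u^*G[N]$. The functor $u^*[N]$ preserves simple objects on the special fiber \cite[4.2.6.2]{BBD}. So the image of $r_0$ lies in $Q^{\mathrm c}$, and the length of $Q^{\mathrm c}$ equals that of $\pH^{-N}(Ru_*Q^{\mathrm c})$.

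We compute $\pH^{-N}(Ru_*K_H)$ in two ways. By the projective bundle formula, it is $\bigoplus_{s=0}^{N-1}\pH^{-1-2s}(K)$. On the other hand, ii) for $h$ and the isomorphisms $r_b$ for $b<0$ show that it is
\[
\pH^{-N}(Ru_*Q_0)\oplus\bigoplus_{s=1}^{N}\pH^{-1-2s}(K).
\]
Hence $Q^{\mathrm c}$ has length at most $l_{-1}$, and the monomorphism $r_0$ is an isomorphism onto $Q^{\mathrm c}$. Apply this to $\DD P$ and dualize. We find that $g_0$ restricts to an isomorphism on $Q^{\mathrm c}$. Thus $g_0\circ r_0$ is an isomorphism.
\end{proof}

\section{The decomposition theorem for excellent schemes}
In this section, a regular base scheme is equipped with the dimension function $y\mapsto-\dim\OO_y$. With this normalization, pull-back by a regular morphism between such schemes is $t$-exact.

\subsection{Restriction to a transversal slice}
Let $\sigma\colon S\hookrightarrow S'$ be a closed immersion of regular local schemes of codimension $m$, and $y$ the closed point of $S$. The cycle class of $S$ defines a natural transformation
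\[
\gamma_L\colon\sigma^*L(-m)[-2m]\longrightarrow\sigma^!L.
\]
Following \cite[Section 8]{Sai}, we call $L$ \emph{transversal} if $\gamma_L$ is an isomorphism. This property is stable under direct summands and cones.

\begin{lem}\label{lem:transversal}
\begin{enumerate}
\item Let $g\colon W\to S'$ be proper, with $W$ regular and $W\times_{S'}S$ regular of codimension $m$ in $W$. If $G\in D(W)$ has lisse cohomology, then $Rg_*G$ is transversal.
\item If $P$ is perverse and transversal, then $\sigma^*P$ is perverse.
\item Let $Z\subset S'$ be a regular closed subscheme of dimension $m$ such that $Z\times_{S'}S$ is the reduced point $y$. Assume that $P$ is transversal and that $i_Z^!P$ has lisse cohomology. Then the map $i_y^!\sigma^*P\to i_y^*\sigma^*P$ is isomorphic to the stalk at $y$ of $i_Z^!P\to i_Z^*P$.
\end{enumerate}
\end{lem}

\begin{proof}
By proper base change, $\gamma_{Rg_*G}$ is the direct image of the cup product with the pull-back of the class of $S$. This pull-back is the class of $W\times_{S'}S$, so i) follows from absolute purity.

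For ii), note that $S$ is cut out by $m$ equations. Apply $m$ times the $t$-exactness of the direct images under an affine open immersion. For the dimension function restricted from $S'$, we get $\sigma^*P\in\pD^{\ge-m}$ and $\sigma^!P\in\pD^{\le m}$. By transversality, $\sigma^*P$ lies in the single degree $-m$. This is the claim, since the normalized function on $S$ is larger by $m$.

For iii), let $v$ be the inclusion of $S'\setminus Z$, and consider the triangle
\[
i_{Z*}i_Z^!P\longrightarrow P\longrightarrow Rv_*v^*P\longrightarrow.
\]
The first term is transversal by i), hence so is the third. Therefore $\sigma^*Rv_*v^*P$ is a shifted twist of $\sigma^!Rv_*v^*P$, which is a direct image from $S\setminus\{y\}$. The complex $\sigma^*i_{Z*}i_Z^!P$ is supported at $y$. So $\sigma^*$ carries the triangle above to the localization triangle of $\sigma^*P$ at $y$.
\end{proof}

\subsection{Approximation}
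\begin{prop}\label{prop:approx}
Let $R$ be a power series ring over a Cohen ring of residue characteristic $p$. Put $S=\Spec R$ and $d=\dim R$, and let $y$ be the closed point. Let $X\subset\PP^N_S$ be a regular closed subscheme of pure codimension $c$, with $X[1/p]$ finite over $S[1/p]$. Then there exist a regular scheme $T$ of finite type over $\Z_{(p)}$, a morphism $h\colon S\to T$, and closed subschemes $X_T\subset\PP^N_T$ and $Z\subset T$ with the following properties:
\begin{enumerate}
\item $X_T$ is regular of pure codimension $c$, $X_T\times_TS=X$, and $X_T[1/p]$ is finite over $T[1/p]$.
\item $Z$ is regular, irreducible and of codimension $d$, and $Z\times_TS$ is the reduced point $y$.
\item The direct image of $\Ql$ under $X_T\to T$ has lisse cohomology on $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
The homomorphism $\Z_{(p)}\to R$ is regular. By Popescu's theorem \cite{Pop}, $R$ is a filtered colimit of smooth $\Z_{(p)}$-algebras $B$. For a suitable $\phi\colon B\to R$, the subscheme $X$ descends to $X_B\subset\PP^N_B$, which is locally defined by $c$ equations and is finite over $B[1/p]$.

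Let $b$ be the image of $y$, and $Z_0$ its closure. Shrink $\Spec B$ around $b$ so that $Z_0$ is regular and defined by a regular sequence $s_1,\dots,s_e$, and so that the direct image of $\Ql$ has lisse cohomology on $Z_0$. Choose regular parameters $x_1,\dots,x_d$ of $R$, and write $\phi(s_\mu)=\sum_\nu a_{\mu\nu}x_\nu$ with $a_{\mu\nu}\in R$. Put
\[
T=\Spec B[\xi_\nu,\alpha_{\mu\nu}]\Big/\Bigl(s_\mu-\sum_\nu\alpha_{\mu\nu}\xi_\nu\Bigr)_{1\le\mu\le e},\qquad Z=\{\xi_1=\dots=\xi_d=0\}\subset T.
\]
Define $h$ by $\xi_\nu\mapsto x_\nu$ and $\alpha_{\mu\nu}\mapsto a_{\mu\nu}$, and put $X_T=X_B\times_BT$.

We have $Z=Z_0\times\A^{de}$. This is a regular subscheme of codimension $e+d$ in $\Spec B[\xi,\alpha]$, defined by the $e$ equations of $T$ and the $d$ elements $\xi_\nu$. Hence $T$ is regular along $Z$, and $Z$ has codimension $d$ in $T$. After shrinking $T$ around $t=h(y)$, it is regular, and ii) and iii) hold.

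Let $x'$ be a point of $X_T$ over $t$, and $x\in X$ a point above $x'$ and $y$. Since $X$ is regular of codimension $c$, the $c$ local equations of $X_T$ become linearly independent in $\mathfrak m_x/\mathfrak m_x^2$, computed on $\PP^N_S$. Hence they are linearly independent in $\mathfrak m_{x'}/\mathfrak m_{x'}^2$, computed on $\PP^N_T$. So $X_T$ is regular of codimension $c$ along the fiber over $t$. As $X_T\to T$ is proper, i) holds after shrinking $T$ again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The property ii) follows from i). By Lemma \ref{lem:split}, it suffices to prove the following for each $y\in Y$: the property i) holds near $y$, and every $\theta_y(\pH^aK)$ is an isomorphism.

If $y$ has characteristic $0$, then $f$ is finite near $y$. There $K$ is an intersection complex, since finite direct images commute with intermediate extensions. So assume that $y$ has characteristic $p>0$. By regular base change, we may replace $Y$ by the spectrum of $\widehat\OO_{Y,y}$. This is a closed subscheme of $S=\Spec R$, with $R$ as in Proposition \ref{prop:approx}, so we may replace $Y$ by $S$. After replacing $\lambda$ by a multiple, we have $X\subset\PP^N_S$ of pure codimension $c$, the class $\lambda$ is the hyperplane class, and $K=Rf_*\Ql[N-c]$.

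Take $h\colon S\to T$, $X_T$ and $Z$ as in Proposition \ref{prop:approx}. Let $K_T$ be the direct image of $\Q_{\ell,X_T}[N-c]$, so that $K=h^*K_T$. The theorem holds for $X_T\to T$. Indeed, this can be checked after the regular surjective base change from $\Z_{(p)}$ to $\Z_p$. Then Theorem \ref{thm:dec} applies to the flat components of $X_T$, and \cite[5.4.10]{BBD} together with (W1) and (W4) applies to the components of characteristic $p$. In particular, $K_T\cong\bigoplus_aP^a[-a]$, where $P^a=\pH^a(K_T)$.

Let $\sigma\colon S\to T\times_{\Z_{(p)}}S$ be the graph of $h$, and $S'$ the localization of its target at $\sigma(y)$. The projection $\mathrm{pr}\colon S'\to T$ is a regular morphism, because $S$ is regular over $\Z_{(p)}$. Hence $\sigma\colon S\to S'$ is a closed immersion of regular local schemes, say of codimension $m$. The scheme $X_T\times_TS'$ is regular of codimension $c$ in $\PP^N_{S'}$, so $X$ has codimension $m$ in it. By Lemma \ref{lem:transversal} i), $\mathrm{pr}^*K_T$ is transversal, and so is each $\mathrm{pr}^*P^a$. By Lemma \ref{lem:transversal} ii), $h^*P^a$ is perverse. Therefore $\pH^a(K)=h^*P^a$, and the Lefschetz maps for $K$ are the pull-backs of those for $K_T$. This proves i).

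The complex $i_Z^*K_T$ has lisse cohomology. Since $K_T$ is self-dual up to a twist and $Z$ is regular, so has $i_Z^!K_T$. The same is then true for the direct summands $P^a$. Consider the map of lisse sheaves
\[
H^d(i_Z^!P^a)\longrightarrow H^d(i_Z^*P^a).
\]
Its stalk at the generic point $z$ of $Z$ is $\theta_z(P^a)$, which is an isomorphism. Hence it is an isomorphism at $h(y)$. Now $\mathrm{pr}^{-1}(Z)$ is regular of dimension $m$ and meets $S$ in the reduced point $y$. By regular base change and Lemma \ref{lem:transversal} iii), the stalk at $h(y)$ of the map above is $\theta_y(h^*P^a)$. This completes the proof.
\end{proof}

\subsection{Isolated singularities}
\begin{cor}\label{cor:link}
\begin{enumerate}
\item Let $Y$ be flat and of finite type over $\OO$, and $y$ a closed point of $Y_k$. Assume that $\OO_{Y,y}$ is equidimensional of dimension $n$, with regular punctured spectrum. Let $L$ be the punctured spectrum of its strict henselization. Then $H^m(L,\Ql)$ has weights $\le m$ for $m<n$, and weights $\ge m+1$ for $m\ge n$.
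\item Let $A$ be a strictly henselian excellent local domain of dimension $n\ge1$ and of positive residue characteristic. Let $X\to\Spec A$ be a projective birational morphism from a regular scheme, which is an isomorphism over the punctured spectrum. Let $E$ be the closed fiber. Then the natural map
\[
H^m_E(X,\Ql)\longrightarrow H^m(E,\Ql)
\]
is injective for $m\le n$ and surjective for $m\ge n$.
\end{enumerate}
\end{cor}

\begin{proof}
For i), shrink $Y$ so that it is equidimensional and $Y\setminus\{y\}$ is regular. Then $\IC_Y$ is the intermediate extension of $\Ql[n]$ from $Y\setminus\{y\}$. Hence $H^m(L,\Ql)$ equals $H^{m-n}(i_y^*\IC_Y)$ for $m<n$, and $H^{m-n+1}(i_y^!\IC_Y)$ for $m\ge n$. The claim follows from Theorem \ref{thm:main2} i).

For ii), take the dimension function with $\delta(y)=0$ at the closed point $y$. By Theorem \ref{thm:main}, $K=Rf_*\Ql[n]$ is the direct sum of the intersection complex of $\Spec A$ and a complex supported at $y$. The map in question is $H^{m-n}(i_y^!K)\to H^{m-n}(i_y^*K)$. It is the identity on the second summand. The first summand has its costalk in degrees $\ge1$ and its stalk in degrees $\le-1$.
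\end{proof}

For $n=2$, the assertion ii) is the non-degeneracy of the intersection matrix of the exceptional curves.

\end{document}
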